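\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem{example}[equation]{Example}

\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1.} \textit{#2}\par\nobreak\smallskip}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dv}{div}
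\newcommand{\HHom}{\mathscr{H}\!\mathit{om}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\red}{\mathrm{red}}

\begin{document}
\title[Injectivity theorems for proper morphisms]{Injectivity theorems for proper morphisms\\ of stacks, formal schemes, and analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Murayama established injectivity, torsion-freeness, and vanishing theorems for generalized normal crossing pairs under locally projective morphisms of stacks, formal schemes, and analytic spaces of equal characteristic zero. We remove the projectivity hypothesis. For formal schemes and for rigid, Berkovich, and adic spaces, the theorems hold for every proper morphism, with no substitute for a K\"ahler condition. For stacks they hold for proper Deligne--Mumford morphisms, and for complex spaces they hold near any fiber in Fujiki's class $\cC$. Examples show that neither of these last two conditions can be omitted. The proof reduces the relative statements to Hodge theory on a single fiber, and uses no algebraization.
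\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Following Murayama \cite{Mur}, we consider spaces of equal characteristic zero of the following types.
\begin{enumerate}
\item[(0)] Algebraic stacks.
\item[(I)] Formal schemes.
\item[(II)] Semianalytic germs of complex analytic spaces.
\item[(III)] Berkovich spaces over a complete non-Archimedean field $k$.
\item[(III$'$)] Rigid spaces over a complete non-trivially valued non-Archimedean field $k$.
\item[(IV)] Adic spaces locally of weakly finite type over such a field $k$.
\end{enumerate}
In cases (0) and (I), base spaces are assumed to be locally Noetherian and locally quasi-excellent, and to carry a dualizing complex (a $c$-dualizing complex in case (I)).

The theorems of Koll\'ar \cite{Kol86} and Esnault--Viehweg \cite{EV92}, as extended by Ambro and Fujino, underlie the theory of log canonical pairs and quasi-log structures. For varieties, Ambro \cite{Amb20} treats generalized normal crossing pairs and proper morphisms. Murayama \cite{Mur} treats proper morphisms of schemes by Noetherian approximation, and then passes to the categories above by GAGA. The resulting statement \cite[Theorem A]{Mur} concerns \emph{locally projective} morphisms. Proper morphisms of formal or analytic spaces need not be algebraizable, and Chow's lemma fails for them, so GAGA does not reach the general case.

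Over $\CC$, results beyond the projective case are known under a K\"ahler hypothesis on a neighborhood of the fiber. They are due to Takegoshi \cite{Tak95} for manifolds, and to Fujino \cite[Theorem 3.1]{Fuj} and Chan--Choi--Matsumura \cite{CCM} for reduced simple normal crossing pairs. For arbitrary proper morphisms of rigid spaces or formal schemes, we know of no earlier proof even of the torsion-freeness of $R^if_*\omega_X$ with $X$ regular and $f$ dominant.

\subsection{Injectivity, torsion-freeness, and vanishing theorems}
Our main result replaces local projectivity by the following condition on a proper morphism $f$.
\begin{enumerate}
\item[(P)] In case (0), $f$ is relatively Deligne--Mumford. In case (II), the reduced fibers of $f$ lie in Fujiki's class $\cC$. In cases (I), (III), (III$'$), and (IV), there is no condition.
\end{enumerate}
Recall that class $\cC$ consists of the holomorphic images of compact K\"ahler manifolds. Since a germ may be taken at a point, in case (II) it is enough to assume (P) for one fiber to get conclusions near that fiber.

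\begin{mainthm}\label{thm:main}
Let $f\colon X\to Y$ be a proper morphism of spaces of one of the types \textup{(0)--(IV)} satisfying \textup{(P)}. Let $(X,B)$ be a generalized normal crossing pair or, more generally, a Stanley--Reisner pair \textup{(Definition \ref{def:sr})}. Let $\sL$ be an invertible sheaf on $X$, and let $r>0$ be an even integer such that $rB$ is integral.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Esnault--Viehweg injectivity)} If $\sL^{r}\simeq\omega^{[r]}_{(X,B)}$ and $D$ is an effective Cartier divisor supported in $\Supp(B)$, then $R^if_*\sL\to R^if_*(\sL(D))$ is injective for all $i$.
\item \textup{(Tankeev--Koll\'ar injectivity)} Assume $\sL^{r}\simeq\omega^{[r]}_{(X,B)}\otimes\sH$ with $\sH$ invertible and $f$-generated. If $D$ is the divisor of a section of $\sH$ that vanishes identically on no log canonical center, then $R^if_*\sL\to R^if_*(\sL(D))$ is injective for all $i$.
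\item \textup{(Koll\'ar torsion-freeness)} For $\sL$ as in \textup{(ii)}, each associated subspace of $R^if_*\sL$ is the image of a log canonical center of $(X,B)$.
\item \textup{(Ohsawa--Koll\'ar vanishing)} Let $g\colon Y\to Z$ be a proper morphism such that $g\circ f$ satisfies \textup{(P)}, and let $\sA$ be a $g$-ample invertible sheaf. If $\sL^{r}\simeq\omega^{[r]}_{(X,B)}\otimes f^*\sA$, then $R^pg_*R^qf_*\sL=0$ for all $p>0$ and all $q$.
\end{enumerate}
\end{mainthm}

Irreducible components of $X$ count as log canonical centers. The parity of $r$ is no restriction, as one may square all the data. Thus Theorem \ref{thm:main} contains \cite[Theorem A]{Mur}. Condition (P) cannot be omitted: without it, each of (i)--(iv) fails both for stacks and for complex manifolds (\S\ref{sec:examples}). We do not treat the semipositive Hermitian twists allowed in \cite{Tak95,CCM}.

\subsection{Hodge theory on a fiber}
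The only Hodge-theoretic input is an absolute statement. A \emph{proper $k$-space} will mean one of the following, with $k$ of characteristic zero:
\begin{itemize}
\item a proper Deligne--Mumford stack over a field $k$;
\item a compact complex space whose reduction is in class $\cC$, with $k=\CC$;
\item a proper rigid space over $k$.
\end{itemize}
Complexes of such spaces are defined in \S\ref{sec:complexes}.

\begin{mainthm}\label{thm:hodge}
If $T_\bullet$ is a complex of smooth proper $k$-spaces, then $H^n(T_\bullet,\Omega^\bullet)\to H^n(T_\bullet,\cO)$ is surjective for all $n$.
\end{mainthm}

Over $\CC$ this follows from Deligne's theory \cite{Del74}, and over $p$-adic fields from Scholze's comparison theorem \cite{Sch13}. Guo \cite{Guo} proves the corresponding degeneration for a singular proper $p$-adic rigid space. In residue characteristic zero we use an argument in the style of Du Bois--Jarraud \cite{DBJ74}. General ground fields are handled by the spreading out method of Conrad--Gabber, as presented in \cite[\S13]{BMS18}.

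\subsection{Overview of the proof}
Fix $y\in Y$. After blowing up, the fiber over $y$ is a divisor $F$ with $\cO_X(-F)$ relatively generated. We filter $\sL$ by the multiplier ideals of the divisors $cF$. A nonzero class in $(R^if_*\sL)_y$ then has a nonzero leading term, which lives on a reduced divisor inside the fiber. Proposition \ref{prop:key} shows that the leading term survives when poles are allowed. Its proof combines Theorem \ref{thm:hodge} with the logarithmic connections of \cite{EV92} and with Ishida's description of the dualizing complex. Injectivity on each stratum would not formally give injectivity on $X$, which is why we need Hodge theory for a whole complex of spaces. For vanishing theorems near the closed fiber of a scheme over $k[[t]]$, compare \cite[Appendix B]{BFJ16} and \cite[\S5.2]{MN15}.

\subsection{Notation}
Powers of invertible sheaves are tensor powers. In case (IV), proper morphisms are required to be of finite type. In case (0), hypotheses and conclusions are read after smooth base change to affine schemes. Associated subspaces are defined on affinoids by associated primes, as in \cite[\S2.2]{Mur}. All assertions are local on the base, so we work with quasi-compact spaces.

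\section{Preliminaries on spaces}

\subsection{Affinoids and local rings}
We use affinoids as in \cite[\S2.1]{Mur}, taking \'etale affine charts on Deligne--Mumford stacks. Their rings are excellent and the restriction maps are regular. Normalizations, blowups, and direct images under projective morphisms can be computed over these rings by GAGA. See \cite[\S6 and Appendices B, C]{AT19} and \cite[\S\S23--25]{LM}, and see \cite{KS21} for excellence in case (I).

By a \emph{local ring of $X$} we mean the strict henselization of the ring of an affinoid at a prime ideal. We use the \'etale topology, which in case (II) means the Euclidean topology. In every case, higher direct images of coherent sheaves under proper morphisms are coherent.

\subsection{Fibers}
Most of the proof takes place in the following setting.

\begin{situation}\label{sit}
The morphism $f\colon X\to Y$ is proper, of type (0), (I), (II), or (III$'$), and satisfies (P). The space $Y$ is affinoid with ring $A$, and $y\in Y$ is the point given by a maximal ideal $\fm\subseteq A$. In cases (0) and (I), $k$ denotes a coefficient field of $\widehat{A_\fm}$.
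\end{situation}

The closed subspaces of $X$ on which $\fm$ is nilpotent are proper $k$-spaces. Condition (P) is inherited by any space projective over $X$, because class $\cC$ is stable under subspaces and projective morphisms \cite[\S4]{Fjk78}.

Let $S$ be a regular space projective over $X$. In cases (0) and (I), $\Omega^\bullet_S$ will denote the complex of continuous differential forms over $k$ on the completion of $S$ along the fiber. In all cases $\Omega^1_S$ is locally free, and the differentials of a regular system of parameters at a closed point of the fiber form a local basis.

\subsection{Duality}
In cases (0) and (I), $\omega_X^\bullet$ is the exceptional pullback of the dualizing complex of the base. In the analytic cases it is the canonical dualizing complex, given by $\RR\HHom(\cO_X,\Omega^N[N])$ for a local embedding in a smooth space of dimension $N$. These complexes are compatible with exceptional pullback along projective morphisms \cite[\S\S23--25]{LM}.

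\begin{proposition}[Duality on thickened fibers]\label{prop:duality}
In Situation \ref{sit}, fix $n\ge1$. There are an integer $n_0$ and isomorphisms
\[
\Hom_k\bigl(H^i(X,\sE),k\bigr)\simeq H^{n_0-i}\bigl(X,\RR\HHom(\sE,\omega_X^\bullet)\bigr),
\]
natural in the coherent sheaves $\sE$ killed by $\fm^n$.
\end{proposition}

\begin{proof}
Let $Z=V(\fm^n\cO_X)$. Up to shift, $\RR\HHom(\cO_Z,\omega_X^\bullet)$ is the dualizing complex of $Z$ over $k$. In cases (0) and (I) this holds because the dualizing complex of $A/\fm^n$ is unique up to shift. The assertion is therefore Serre duality for $Z$. See \cite{Har66} for schemes, \cite{Nir,Nee23} for stacks, and \cite{RR70} for complex spaces. For smooth rigid spaces see \cite{vdP92}. We derive the general rigid case from the algebraic theory.

Choose a flat proper formal model $\fZ$ over $k^\circ$ and a pseudo-uniformizer $\pi$. Let $\Spf R\subseteq\fZ$ be open, with a presentation $P=k^\circ\langle x_1,\dots,x_N\rangle\to R$. The $P$-module $R$ is perfect, since $P$ is coherent with regular closed fiber and $R$ is flat over $k^\circ$. Hence the formation of $\RR\Hom_P(R,\Omega_P^N[N])$ commutes with reduction modulo $\pi^m$ and with inverting $\pi$. Two presentations are compared by means of their completed tensor product and a Koszul complex, as in \cite[III, \S\S7--8]{Har66}. So these complexes glue to a complex $\omega_\fZ^\bullet$. Its generic fiber is $\omega_Z^\bullet$, and its reduction modulo $\pi^m$ is the relative dualizing complex of the flat proper scheme $\fZ\otimes k^\circ/\pi^m$.

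The traces of these schemes are compatible with base change \cite[Duality for Schemes]{Stacks}, and so define a map $\RR\Gamma(\fZ,\omega_\fZ^\bullet)\to k^\circ$. For a $k^\circ$-flat coherent model $\mathfrak E$ of $\sE$, we obtain
\[
\RR\Hom(\mathfrak E,\omega_\fZ^\bullet)\longrightarrow\RR\Hom_{k^\circ}\bigl(\RR\Gamma(\fZ,\mathfrak E),k^\circ\bigr).
\]
This is a map of derived $\pi$-complete complexes, and it is an isomorphism modulo $\pi$ by algebraic duality. It is therefore an isomorphism, and we invert $\pi$.
\end{proof}

\subsection{Resolution of singularities}
An \emph{ordered boundary} is a finite ordered family $\{E_i\}$ of locally principal closed subspaces. On a regular space, it is \emph{snc at $x$} if the equations of the members through $x$ form part of a regular system of parameters. Let $\mu$ be a blowup with connected center $Z$ and exceptional divisor $E$. The \emph{complete transform} replaces $E_i$ by $\mu^*E_i-E$ if $Z\subseteq E_i$, and by $\mu^*E_i$ otherwise, and appends $E$.

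\begin{theorem}[{Temkin \cite[Theorems 1.1.3, 1.1.6, and 1.1.13]{Tem18}}]\label{thm:temkin}
The following hold for quasi-compact spaces as above.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A reduced space has a desingularization by blowups over its singular locus, compatible with regular morphisms.
\item Given an ordered boundary of Cartier divisors on a regular space, there is a sequence of blowups with regular centers, lying over the non-snc locus, whose complete transform is snc.
\end{enumerate}
\end{theorem}

The centers in (ii) need not have normal crossings with the intermediate boundaries, and we will not assume that they do.

\section{Stanley--Reisner pairs}

We enlarge the class of generalized normal crossing pairs so that strata may be blown up or added.

\subsection{Definitions}
For a simplicial complex $\Gamma$ on $\{1,\dots,\ell\}$, let $\QQ[\Gamma]$ be the quotient of $\QQ[z_1,\dots,z_\ell]$ by the monomials whose support is not a face. We allow $\Gamma=\{\emptyset\}$. For a connected regular space $S$, define the integer $d(S)$ by $\omega_S^\bullet=\omega_S[d(S)]$.

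\begin{definition}\label{def:sr}
A \emph{Stanley--Reisner space} is a reduced space $X$ with a finite increasing filtration by reduced closed subspaces $X_{\le j}$, subject to the following condition. Every local ring $O$ of $X$ admits a regular homomorphism
\[
\QQ[\Gamma][w_1,\dots,w_m]\longrightarrow O,
\]
sending the variables into the maximal ideal, such that $X_{\le j}$ is locally the union of the regular schemes
\[
X_\gamma=V(z_i: i\notin\gamma),\qquad\gamma\in\Gamma,\quad d(X_\gamma)\le j.
\]
We call the $z_i$ and $w_l$ \emph{coordinates}. A $\QQ$-Cartier divisor is \emph{monomial} if it is locally $\sum b_l\dv(w_l)$ in suitable coordinates. A \emph{Stanley--Reisner pair} $(X,B)$ consists of such a space and a monomial divisor with coefficients in $[0,1]$.
\end{definition}

Any lift of part of a regular system of parameters of $X_\emptyset$ can serve as the $w_l$. Indeed, for a lift $w$ of a full system, flatness and Cohen's theorem give $\hat O\simeq\kappa[[z,w]]/I_\Gamma$, and regularity of a map to $O$ can be tested in $\hat O$. The condition in the definition passes to generizations and is stable under regular base change: one drops the variables that become units and replaces $\Gamma$ by a link.

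We call $X_{\le j}-X_{\le j-1}$ an \emph{open stratum}. Let $\nu_j\colon S_j\to X$ be the normalization of its closure, formed on the spectra of the rings of affinoids. Locally, $S_j$ is the disjoint union of the $X_\gamma$ with $d(X_\gamma)=j$. The images of the connected components of the $S_j$ are the \emph{strata}. The preimage $C_j\subseteq S_j$ of $X_{\le j-1}$ is a normal crossing divisor. Its normalization $\bar C_j$ is finite \'etale over $S_{j-1}$.

The \emph{refinement} of $X$ by a reduced monomial divisor is the structure obtained by regarding the equations of its branches as $z$-coordinates. The \emph{log canonical centers} of $(X,B)$ are the strata of the refinement by $\lfloor B\rfloor$.

\subsection{The dualizing complex and $\omega^{[r]}_{(X,B)}$}

\begin{lemma}[{Ishida's complex; cf.\ \cite[\S5.7]{BH98}}]\label{lem:ishida}
On a Stanley--Reisner space, $\omega_X^\bullet$ is represented by a complex with $\nu_{j*}\omega_{S_j}(C_j)$ in degree $-j$. The differential is restriction to $\bar C_j$, followed by an isomorphism
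\[
\res\colon\omega_{S_j}(C_j)|_{\bar C_j}\xrightarrow{\ \sim\ }\omega_{S_{j-1}}(C_{j-1})|_{\bar C_j},
\]
which is adjunction up to sign, followed by the trace of $\bar C_j\to S_{j-1}$. Locally the sheaves $\omega_{S_j}(C_j)$ have generators $\theta_\gamma$ on the $X_\gamma$ such that $\res(\theta_\gamma)=\pm\theta_{\gamma'}$ for each facet $\gamma'$ of $\gamma$.
\end{lemma}

\begin{proof}
The monomial basis of $\QQ[\Gamma]$ shows that $\cI_{X_{\le j-1}}/\cI_{X_{\le j}}=\nu_{j*}\cO_{S_j}(-C_j)$. Dualizing gives a filtration on $\omega_X^\bullet$ with graded pieces $\nu_{j*}\omega_{S_j}(C_j)[j]$. Since the $j$-th piece sits in degree $-j$, the complex formed by these sheaves and the connecting maps represents $\omega_X^\bullet$. The connecting maps are the adjunction maps along the branches of $C_j$.

The pullback of a dualizing complex of $\QQ[\Gamma]$ to $O$ is dualizing, so it agrees with $\omega_X^\bullet$ up to shift. The last assertion thus reduces to the case of $\QQ[\Gamma]$. There the complex is $\bigoplus_\gamma\QQ[z_i:i\in\gamma]$ with signed restriction maps \cite[Theorem 5.7.3]{BH98}.
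\end{proof}

Let $\omega_X^{[2]}\subseteq\bigoplus_j\nu_{j*}(\omega_{S_j}(C_j)^{2})$ be the subsheaf of sections compatible with the isomorphisms $\res^{2}$. Since $\QQ[\Gamma]=\varprojlim_\gamma\QQ[z_i:i\in\gamma]$, it is invertible, with local generator $\theta^2=(\theta_\gamma^2)_\gamma$. For $r$ even with $rB$ integral, set
\[
\omega^{[r]}_{(X,B)}=\bigl(\omega_X^{[2]}\bigr)^{r/2}(rB).
\]
Comparing local generators shows that this sheaf is unchanged if we refine $X$ by $\lfloor B\rfloor$ and replace $B$ by its fractional part.

\begin{lemma}\label{lem:gnc}
A generalized normal crossing pair is a Stanley--Reisner pair. Its log canonical centers, and its sheaves $\omega^{[r]}_{(X,B)}$ for $r$ even, agree with those of \cite{Amb20,Mur}.
\end{lemma}

\begin{proof}
By definition, the completion of $X$ at a closed point is that of an $S_2$ union of coordinate subspaces $\mathbf A_F$, and $B$ is a combination of the hyperplanes indexed by $\sigma=\bigcap F$. Moreover, every codimension one face of an $F$ that contains $\sigma$ is the intersection of $F$ with another facet. Take the coordinates in $\sigma$ as the $w_l$ and the others as the $z_i$. Then every $X_\gamma$ is an intersection of irreducible components.

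Prime ideals of an excellent henselian local ring $O$ remain prime in $\hat O$. Hence the ideals $(z_i)$, and the ideals $(w_l)$ occurring in $B$, are extended from $O$. They are principal there by faithful flatness. Rescaling by units gives coordinates in $O$. The strata are defined globally as the images of the components of the fiber powers of the normalization of $X$.

The log canonical centers agree by inspection of the local model. The sheaf $\omega^{[r]}_{(X,B)}$ of \cite{Amb20,Mur} is defined by matching residues in codimension one only. It is an invertible sheaf that contains ours and equals it in codimension one. Since $X$ is $S_2$, they coincide.
\end{proof}

\subsection{Transversality}
An ordered boundary on a Stanley--Reisner space is \emph{transversal at $x$} if its restriction to the open stratum through $x$ is snc at $x$. Equivalently, the equations of its members through $x$ can be taken to be distinct $w$-coordinates. The non-transversal locus is closed, being the union of the images of the non-snc loci on the $S_j$. We say \emph{transversal to $(X,B)$} when we use the refinement by $\Supp(B)$.

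\begin{lemma}[Bertini]\label{lem:bertini}
In Situation \ref{sit}, let $(X,B)$ be a Stanley--Reisner pair. Choose finitely many sections generating an invertible sheaf, and let $H$ be the zero locus of a general $\QQ$-linear combination. After shrinking $Y$ around $y$, $H$ is transversal to $(X,B)$. In particular, $(H,B|_H)$ is a Stanley--Reisner pair, and $\omega^{[r]}_{(H,B|_H)}\simeq\omega^{[r]}_{(X,B)}(rH)|_H$.
\end{lemma}

\begin{proof}
Partition the reduced fiber into finitely many smooth locally closed subspaces $P$, each inside an open stratum of the refinement. Resolving its closure makes $P$ an open subspace of a smooth proper $k$-space mapping to $X$. Bertini's theorem holds for such spaces, by generic smoothness (see \cite{BH22} in the rigid case). So $H$ cuts each $P$ in a smooth, possibly empty, divisor. At a closed point $x\in H\cap P$, the equation of $H$ is not in $\fm_x^2$ on $P$, hence not on the open stratum either. Thus the non-transversal locus misses the fiber, and its image in $Y$ is closed. The last formula is adjunction on each $S_j$.
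\end{proof}

\subsection{Blowing up}

\begin{lemma}\label{lem:blowup}
Let $X$ be a Stanley--Reisner space and let $Z\subseteq X$ be a connected closed subspace of one of the following kinds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item a regular subspace of an open stratum, of codimension $a\ge0$ in it;
\item a subspace locally of the form $V(w_1,w_2)$, in which case we put $a=2$.
\end{enumerate}
Let $\mu\colon X'\to X$ be the blowup along $Z$, with exceptional divisor $E$. Then $X'$, filtered by the strict transforms of the $X_{\le j}$, is a Stanley--Reisner space, and
\[
\omega^{[2]}_{X'}=\mu^*\omega_X^{[2]}\bigl(2(a-1)E\bigr).
\]
Let $W$ be a union of strata, containing $Z$ if $a=0$, and let $W'$ be its strict transform. Then pullback of functions gives $\cI_W\simeq\RR\mu_*\bigl(\cI_{W'}((a-1)E)\bigr)$.
\end{lemma}

\begin{proof}
By flat base change we may compute on $\Spec\QQ[\Gamma][w]$. In case (b), only the $w$-coordinates are affected. In case (a), choose coordinates with $Z=V(z,w_1,\dots,w_a)$. The $w_l$-chart of the blowup is a polynomial ring over $\QQ[\Gamma]$. The $z_i$-chart is a polynomial ring over $\QQ[\operatorname{link}(i)]$, with $z_i$ among the polynomial variables. This proves the first assertion, and shows that $E$ is transversal.

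Suppose $X_\gamma\not\subseteq Z$, and let $X'_\gamma$ be its strict transform. Write $C$ and $C'$ for the divisors of smaller strata on these two schemes. Put $c=|\gamma|$ in case (a) and $c=0$ in case (b). Then $X'_\gamma\to X_\gamma$ blows up a regular center of codimension $c+a$, and $\mu^*C=C'+cE$. Hence
\[
K_{X'_\gamma}+C'=\mu^*(K_{X_\gamma}+C)+(a-1)E.
\]
These identifications respect $\res^2$, since they do so away from $E$. This gives the formula for $\omega^{[2]}_{X'}$.

Functions in $\cI_W$ pull back to $\cI_{W'}$. If $a=0$, they pull back to $\cI_{W'}\cap\cO(-E)=\cI_{W'}(-E)$. So the last map is defined. Filter it using the ideals of the $W\cup X_{\le j}$ and of their strict transforms. The graded pieces, indexed by the $X_\gamma\not\subseteq W$, are
\[
\cO_{X_\gamma}(-C)\longrightarrow\cO_{X_\gamma}(-C)\otimes\RR\mu_*\cO_{X'_\gamma}\bigl((c+a-1)E\bigr).
\]
They are isomorphisms, because the center has codimension $c+a\ge1$.
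\end{proof}

The splitting argument in the next proof is that of \cite[Lemma 13]{Amb20}.

\begin{proposition}[Log resolutions]\label{prop:resolution}
Let $(X,B)$ be a Stanley--Reisner pair, $s$ a section of an invertible sheaf, and $t_0,\dots,t_d$ functions on $X$. Put $s'=st_0\cdots t_d$, and let $W$ be the union of the strata contained in $V(s')$. Assume that every log canonical center contained in $V(s')$ is contained in $W$. Then there are a composition of blowups $\mu\colon X'\to X$, a Stanley--Reisner pair $(X',B_0)$, and an ordered boundary $\{E_i\}$ transversal to it, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The divisor $\dv(\mu^*s')$ is a combination of the $E_i$ with positive coefficients, and $\mu^*B-B_0$ is a nonnegative combination of the $E_i$.
\item We have $(t_0,\dots,t_d)\cO_{X'}=\cO_{X'}(-F)$ with $F=\sum n_iE_i$.
\item There are an integral divisor $R=\sum r_iE_i$ and rational numbers $b_i\in[0,1)$ such that, with $B'=B_0+\sum b_iE_i$,
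\[
\omega^{[r]}_{(X',B')}\simeq\mu^*\omega^{[r]}_{(X,B)}(rR),
\]
and pullback defines a split monomorphism $\cI_W\to\RR\mu_*\cO_{X'}(R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{1}{Construction of $\mu$.}
Start with the ordered boundary $\{V(s),V(t_0),\dots,V(t_d)\}$, and take complete transforms throughout. In this step we use the refinement by $\Supp(B)$ and its strict transforms. Let $\Xi$ be the non-transversal locus, let $j$ be minimal with $\Xi\cap X_{\le j}\ne\emptyset$, and put $T=X_{\le j}-X_{\le j-1}$. Then $\Xi\cap T$ is closed in $X$.

First blow up the components of $T$ contained in a member of the boundary. They lie in $\Xi$, so they are closed, and their strict transforms are empty. Now the boundary restricts to Cartier divisors on $T$. Apply Theorem \ref{thm:temkin}(ii) on a quasi-compact neighborhood of $\Xi\cap T$ in $T$, and blow up the same centers in $X$, one connected component at a time. They are closed, since they lie over $\Xi\cap T$, and they are of kind (a).

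As the centers lie in $T$, complete transforms commute with restriction to $T$. So the new boundary is transversal along the strict transform of $T$. Nothing has changed near $X_{\le j-1}$. By induction on $j$, the boundary becomes transversal everywhere.

The divisors of $s$ and of the $t_l$ are now nonnegative combinations of members of the boundary. An ideal generated by such monomials is made invertible by repeatedly blowing up the intersection of two members \cite{Gow05}. These centers are of kind (b), and transversality is preserved.

All our centers are of kind (a) or (b) for the unrefined structure as well, and all lie over $V(s')$. Let $B_0$ be the strict transform of $B$, and let $\{E_i\}$ consist of the nonempty members of the final boundary. Then (i) and (ii) hold.

\step{2}{Proof of \textup{(iii)}.}
Return to the unrefined structure. A center with $a=0$ is a stratum on which $s'$ vanishes, so it lies in the strict transform of $W$. The final strict transform of $W$ is empty by (i). Lemma \ref{lem:blowup} and the projection formula therefore give an integral divisor $K_\mu=\sum e_iE_i$ with
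\[
\omega^{[2]}_{X'}=\mu^*\omega^{[2]}_X(2K_\mu),\qquad\cI_W\simeq\RR\mu_*\cO_{X'}(K_\mu).
\]
Write $\mu^*B=B_0+\sum\beta_iE_i$. Set $r_i=\lceil e_i-\beta_i\rceil$ and $b_i=\beta_i-e_i+r_i$. The displayed formula in (iii) follows, and $R\le K_\mu$.

On each stratum, $1+e_i-\beta_i$ is the log discrepancy of the components of $E_i$ with respect to the normal crossing pair $(S_j,C_j+\nu_j^*B)$. It is nonnegative, and it vanishes only if these components map onto log canonical centers. Such centers lie in $V(s')$, hence in $W$. Thus $r_i\ge-1$, with equality only if $\mu(E_i)\subseteq W$. Pullback consequently gives maps
\[
\cI_W\longrightarrow\RR\mu_*\cO_{X'}(R)\longrightarrow\RR\mu_*\cO_{X'}(K_\mu),
\]
whose composition is an isomorphism.
\end{proof}

\section{Hodge theory for complexes of proper spaces}

\subsection{Complexes of spaces}\label{sec:complexes}
Fix a proper $k$-space $G$, and consider the big \'etale site of smooth $k$-spaces with a separated representable morphism to $G$. The base $G$ matters only for stacks, where it makes this site an ordinary category. Let $\QQ[T]$ be the free sheaf of $\QQ$-vector spaces on $T$.

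A \emph{correspondence} from $T'$ to $T$ is a diagram $T'\leftarrow U\to T$ whose left arrow is finite \'etale. Summing over local sections of that arrow gives a map $\QQ[T']\to\QQ[T]$.

\begin{definition}
A \emph{complex of smooth proper $k$-spaces} is a complex of sheaves
\[
\cdots\longrightarrow\QQ[T_2]\longrightarrow\QQ[T_1]\longrightarrow\QQ[T_0],
\]
where the $T_n$ are smooth proper $k$-spaces and the differentials are $\QQ$-linear combinations of correspondences. For a bounded below complex of sheaves $\mathscr F$, put $H^n(T_\bullet,\mathscr F)=\Ext^n(\QQ[T_\bullet],\mathscr F)$.
\end{definition}

Thus $H^*(T_\bullet,\mathscr F)$ is the cohomology of the total complex of the $\RR\Gamma(T_n,\mathscr F)$, computed with an injective resolution of $\mathscr F$.

\subsection{Proof of Theorem \ref{thm:hodge}}
Since $H^n$ involves only $T_0,\dots,T_{n+1}$, we may assume that the complex is bounded.

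\step{1}{Reduction to a finite diagram of morphisms.}
For a finite \'etale cover $P_n\to T_n$, the map $p_n\colon\QQ[P_n]\to\QQ[T_n]$ has a section $\sigma_n$ given by averaging. Take $P_0=T_0$. Inductively choose $P_{n+1}$ to split the finite \'etale maps occurring in $\sigma_n\partial$, where $\partial$ is the differential. Then $\partial'=\sigma_n\partial p_{n+1}$ is a linear combination of morphisms on each component of $P_{n+1}$. We have $\partial'^2=0$, and $T_\bullet$ is a direct summand of $P_\bullet$.

Distinct morphisms from a connected smooth space remain distinct on every nonempty \'etale chart. So $\partial'^2=0$ also holds as an identity of formal linear combinations of morphisms. We may thus assume that $T_\bullet$ is built from a finite commutative diagram, whose arrows lower the degree, by taking linear combinations of arrows. The same combinations give a complex for any other diagram of the same shape.

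\step{2}{The algebraic and complex analytic cases.}
By the Lefschetz principle we may take $k=\CC$. A manifold in class $\cC$ has a Hodge decomposition. So does a smooth proper Deligne--Mumford stack, whose coarse space is a Moishezon $V$-manifold with the same Hodge and de Rham cohomology. See \cite[Chapter 2]{PS08} for both facts. Each $\RR\Gamma(T_n,\QQ)$ is therefore a Hodge complex of weight zero. The total complex is a mixed Hodge complex, so the spectral sequence of its Hodge filtration degenerates at $E_1$ \cite[(8.1.9), (8.1.15)]{Del74}. This proves the theorem in these cases.

We record a consequence. Let $Z_\bullet$ be built as in Step 1 from a diagram of proper complex schemes with Du Bois singularities. Then
\begin{equation}\label{eq:db}
H^n(Z_\bullet,\CC)\longrightarrow H^n(Z_\bullet,\cO)\quad\text{is surjective.}
\end{equation}
Indeed, replace the diagram by a cubical hyperresolution (\cite[Expos\'e I]{GNAPGP88}, \cite[Theorem B]{Mur}). This changes neither side and produces a complex of smooth proper schemes.

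\step{3}{Rigid spaces over a discretely valued extension of $\QQ_p$ with perfect residue field.}
For $T$ smooth and proper over $k$, Scholze \cite[Corollary 6.13, Theorem 7.11 and its proof, Theorem 8.4]{Sch13} gives filtered quasi-isomorphisms
\[
\RR\Gamma(T_{\bar k},\hat\ZZ_p)\otimes_{\ZZ_p}B_\dR\longrightarrow
\RR\Gamma(T_{\bar k},\cO\mathbf B_\dR\otimes\Omega^\bullet)\longleftarrow
\RR\Gamma(T,\Omega^\bullet)\otimes_kB_\dR,
\]
where the first two terms use the pro-\'etale site. They are induced by maps of sheaves that are natural in $T$. Taking resolutions on the total topos of our diagram, we obtain the same quasi-isomorphisms for $T_\bullet$. Comparing first the underlying complexes and then the graded pieces of degree zero gives
\[
\dim_kH^n(T_\bullet,\Omega^\bullet)=\dim_{\QQ_p}H^n(T_{\bullet,\bar k},\QQ_p)=\sum_a\dim_kH^{n-a}(T_\bullet,\Omega^a).
\]
Hence the Hodge spectral sequence degenerates.

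\step{4}{Rigid spaces over $\kappa((t))$, with $\kappa$ algebraically closed of characteristic zero.}
Choose proper flat formal models of the spaces in the diagram, treating targets before sources. Admissible blowups make the arrows extend, and the extensions are unique. By Theorem \ref{thm:temkin}, we can arrange at each stage that the model is regular and that its special fiber has normal crossing support.

Now adjoin a root of $t$ whose order is divisible by all multiplicities, and normalize. This is harmless, since the theorem is insensitive to extension of $k$. We get a diagram $\fT_\bullet$ of flat proper formal $\kappa[[t]]$-schemes. Their special fibers are \'etale locally quotients of reduced normal crossing varieties by finite groups. They are therefore Du Bois \cite[Corollary 2.4]{Kov99}.

Let $\fT_{\bullet,m}$ be the reduction modulo $t^{m+1}$, and use relative differential forms. The map
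\[
H^n(\fT_{\bullet,m},\Omega^\bullet)\longrightarrow H^n(\fT_{\bullet,0},\cO)
\]
is surjective. To see this we may take $\kappa=\CC$. By GAGA, the map \eqref{eq:db} for $\fT_{\bullet,0}$ then factors through it, by way of $\CC\to\Omega^\bullet$ on the analytification of $\fT_{\bullet,m}$. All these spaces are finite-dimensional, so we may pass to the limit over $m$. Thus the composition
\[
H^n(\fT_\bullet,\Omega^\bullet)\longrightarrow H^n(\fT_\bullet,\cO)\longrightarrow H^n(\fT_{\bullet,0},\cO)
\]
is surjective. The second map has kernel $tH^n(\fT_\bullet,\cO)$. The first is a map of finite $\kappa[[t]]$-modules, so it is surjective by Nakayama's lemma. Now invert $t$.

\step{5}{Rigid spaces over an arbitrary field.}
We apply the method of \cite[\S13]{BMS18} to a diagram. We may assume that $k$ is algebraically closed, with residue field $\kappa$. Choose a complete discrete valuation subring $\Lambda\subseteq k^\circ$ with residue field $\kappa$ and uniformizer $\pi$: take $W(\kappa)$ in positive residue characteristic, and $\kappa[[\pi]]$ otherwise. Choose a diagram $\fT$ of flat proper formal models over $k^\circ$, with closed fiber $\fT_\kappa$.

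Flat deformations of the diagram $\fT_\kappa$ over Artinian local $\Lambda$-algebras satisfy Schlessinger's gluing conditions \cite{Sch68}, by taking fiber products of structure sheaves. The tangent space is finite-dimensional. Indeed, this holds for each proper scheme in the diagram, and the lifts of an arrow $u$ form a torsor under $\Hom(u^*\Omega^1,\cO)$ when they exist. So there is a versal formal deformation $\mathfrak U$ over a ring $R=\Lambda[[x_1,\dots,x_e]]/J$.

Each $k^\circ/\pi^m$ is a filtered union of Artinian local $\Lambda$-algebras with residue field $\kappa$. Suppose that $\fT/\pi^m$ has been identified with the pullback of $\mathfrak U$ along a map $R\to k^\circ/\pi^m$. By finite presentation, $\fT/\pi^{m+1}$ descends to an Artinian subalgebra of $k^\circ/\pi^{m+1}$. After enlarging that subalgebra, the map and the identification descend to its image in $k^\circ/\pi^m$. Versality lifts both. In the limit we get a local map $R\to k^\circ$ along which $\mathfrak U$ pulls back to $\fT$.

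Choose $q$ with $|x_i|^q\le|\pi|$ in $k$ for all $i$. The map factors through the $\pi$-adic completion of $R[y_1,\dots,y_e]/(x_i^q-\pi y_i)$, which is topologically of finite type over $\Lambda$. Hence our diagram is the fiber, at a point $\xi\colon A_0\to k$, of a diagram of flat proper spaces over an affinoid $\Lambda[1/\pi]$-algebra $A_0$. Dividing by the kernel, we may assume that $\xi$ is injective.

There is a nonzero $h\in A_0$ such that, where $h\ne0$, the families are smooth and the finite modules $H^n(\Omega^\bullet)$ and $H^n(\cO)$ are free for all $n$, as are the cokernels of the maps between them. Over this locus their formation commutes with base change. The locus contains $\xi$ and a classical point. At the classical point the cokernels vanish by Steps 3 and 4. So they vanish at $\xi$. \qed

\section{Injectivity, torsion-freeness, and vanishing theorems}

\subsection{Injectivity along a divisor in the fiber}

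\begin{proposition}\label{prop:key}
In Situation \ref{sit}, let $(X,\Delta)$ be a Stanley--Reisner pair. Let $G$ be a reduced monomial divisor contained in the fiber over $y$, such that $\Delta+G$ is monomial and $\Delta$ and $G$ have no common branch. Let $\sM$ be invertible with $\sM^r\simeq\omega^{[r]}_{(X,\Delta)}$. Then
\[
H^i\bigl(X,\sM(G)/\sM\bigr)\longrightarrow H^i\bigl(X,\sM(D+NG)/\sM(D)\bigr)
\]
is injective for all $i$, all $N\ge1$, and all effective integral monomial divisors $D$ supported in $\Supp(\Delta)$.
\end{proposition}

\begin{proof}
We use the same letter for a monomial divisor and for its pullback to $S_j$, and we omit the functors $\nu_{j*}$.

\step{1}{The dual statement.}
Set $\sV_j=\omega_{S_j}(C_j)\otimes\nu_j^*\sM^{-1}$. By Lemma \ref{lem:ishida}, these sheaves form a complex $\sV_\bullet$ representing $\RR\HHom(\sM,\omega_X^\bullet)$. Dualize the two-term resolutions of the sheaves in the statement. By Proposition \ref{prop:duality}, we must show that
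\begin{equation}\label{eq:dual}
\sV_\bullet(-D)/\sV_\bullet(-D-NG)\longrightarrow\sV_\bullet/\sV_\bullet(-G)
\end{equation}
is surjective on hypercohomology.

\step{2}{Logarithmic de Rham complexes.}
We have $\sV_j^r\simeq\cO_{S_j}(-r\Delta)$, and there is a unique logarithmic connection on $\sV_j$ for which this isomorphism is horizontal. Locally write $\Delta=\sum\delta_l\dv(w_l)$ with $0<\delta_l\le1$. Choose a generator $e$ of $\sM$ with $e^r=\theta^r\prod w_l^{-r\delta_l}$. The generators $v_\gamma=\theta_\gamma\otimes e^{-1}$ then satisfy
\[
v_\gamma^r=\prod w_l^{r\delta_l},\qquad
\nabla v_\gamma=\sum\delta_l\frac{dw_l}{w_l}\otimes v_\gamma,\qquad
\res(v_\gamma)=\pm v_{\gamma'}.
\]
Consider the quotient complexes
\[
K_j(D,N)=\frac{\Omega^\bullet_{S_j}(\log\Delta)\otimes\sV_j(-D)}{\Omega^\bullet_{S_j}(\log(\Delta+G))\otimes\sV_j(-D-NG)}.
\]
Pullback of forms to $\bar C_j$, followed by $\res$ and the trace, maps $K_j(D,N)$ to $K_{j-1}(D,N)$. In the bases $v_\gamma$ these maps are restrictions of forms, with the signs of Lemma \ref{lem:ishida}. So we obtain a double complex $K(D,N)$. The natural map $K(D,N)\to K(0,1)$ is \eqref{eq:dual} in form degree zero.

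This map is a quasi-isomorphism, by the argument of \cite[\S2]{EV92}. Namely, suppose that a rank one logarithmic connection $\sV$ has residue $\lambda\ne0$ along $w=0$. Contraction with $w\,\partial/\partial w$ is a homotopy from multiplication by $\lambda$ to zero on the logarithmic de Rham complex of $\sV/w\sV$. That complex is therefore acyclic. We apply this locally, one branch at a time, to the numerators and to the denominators. The residues that occur are at least $\delta_l>0$ along $\Delta$, and at least $1$ along $G$.

It is now enough to prove that
\begin{equation}\label{eq:edge}
H^n\bigl(K(0,1)\bigr)\longrightarrow H^n\bigl(\sV_\bullet/\sV_\bullet(-G)\bigr)
\end{equation}
is surjective for all $n$.

\step{3}{Cyclic covers.}
Let $\tilde S_j\to S_j$ be the cyclic cover with algebra $\bigoplus_{a=0}^{r-1}\sV_j^a(\lfloor a\Delta\rfloor)$. Let $\hat S_j$ be its desingularization from Theorem \ref{thm:temkin}(i), with projection $\rho\colon\hat S_j\to S_j$. Put $\Sigma_j=(\rho^{-1}\Delta)_\red$ and $\hat G_j=\rho^*G$.

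Locally, $\tilde S_j$ is the pullback, along the regular morphism given by the $w_l$ occurring in $\Delta$, of the normalization of $\{v^r=\prod w_l^{r\delta_l}\}$. By functoriality, $\hat S_j$ is the pullback of its desingularization $U$. This desingularization is equivariant, so over $\bar\QQ$ it is a disjoint union of smooth toric varieties. Note that $U$ is the same for all $\gamma$.

It follows that $\hat G_j+\Sigma_j$ is a reduced normal crossing divisor, and that logarithmic forms pull back isomorphically:
\[
\rho^*\Omega^1(\log\Delta)=\Omega^1(\log\Sigma_j),\qquad
\rho^*\Omega^1(\log(\Delta+G))=\Omega^1(\log(\Sigma_j+\hat G_j)).
\]
The ideal of the toric boundary of $U$ is isomorphic to $\omega_U$. It has no higher direct images, and its sections are spanned by the interior characters. Hence
\begin{equation}\label{eq:eigen}
\RR\rho_*\cO(-\Sigma_j)=\bigoplus_{a=0}^{r-1}\sV_j^a\bigl(\lceil a\Delta\rceil-\Delta_\red\bigr).
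\end{equation}
The summand with $a=1$ is $\sV_j$. Set
\[
\hat K_j=\frac{\Omega^\bullet_{\hat S_j}(\log\Sigma_j)(-\Sigma_j)}{\Omega^\bullet_{\hat S_j}(\log(\Sigma_j+\hat G_j))(-\Sigma_j-\hat G_j)}.
\]
By the projection formula, the terms of $\hat K_j$ are $\rho_*$-acyclic, and $K_j(0,1)$ is the summand $a=1$ of $\rho_*\hat K_j$.

\step{4}{Reduction to Theorem \ref{thm:hodge}.}
For $p,q\ge0$, let $T_{j,p,q}$ be the fiber product over $\hat S_j$ of $p+1$ copies of the normalization of $\hat G_j$ and $q$ copies of the normalization of $\Sigma_j$. It is regular and projective over $G$, so it is a smooth proper $k$-space. In each form degree, $\hat K_j$ is resolved by the total \v Cech complex of the $\Omega^\bullet_{T_{j,p,q}}$ in the indices $p,q$. One checks this on monomial forms in local coordinates, where it reduces to the acyclicity of a simplex.

The isomorphism $\res$ identifies the pullbacks of $\tilde S_j$ and $\tilde S_{j-1}$ to $\bar C_j$. By the local description, it also identifies the pullbacks of $\hat S_j$ and $\hat S_{j-1}$. We obtain correspondences $\tau$ from $T_{j-1,p,q}$ to $T_{j,p,q}$ that commute with the \v Cech differentials.

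Let $\iota$ be the action of $-1\in\boldsymbol\mu_r$; here we use that $r$ is even. Locally, $\tau$ is the sum of the inclusions given by $\gamma'\subseteq\gamma$, each composed with $\iota$ when its sign in Lemma \ref{lem:ishida} is negative. Therefore $\partial=\tau\circ(1-\iota)/2$ satisfies $\partial^2=0$. On $\rho_*\hat K_j$, the map induced by $\partial$ preserves the decomposition \eqref{eq:eigen}, and on the summand $a=1$ it is the differential of $K(0,1)$.

Totalizing in $-j$, $p$, and $q$ gives, after a shift, a complex $T_\bullet$ of smooth proper $k$-spaces. By construction, the maps \eqref{eq:edge} are direct summands of the maps $H^*(T_\bullet,\Omega^\bullet)\to H^*(T_\bullet,\cO)$. They are surjective by Theorem \ref{thm:hodge}.
\end{proof}

\subsection{The relative injectivity theorem}
The following statement implies all parts of Theorem \ref{thm:main}. We allow $s$ to vanish on strata in order to obtain part (iii).

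\begin{theorem}\label{thm:inj}
Let $f\colon X\to Y$ be a proper morphism satisfying \textup{(P)}, and let $(X,B)$ be a Stanley--Reisner pair. Assume $\sL^r\simeq\omega^{[r]}_{(X,B)}\otimes\sH$ with $\sH$ invertible and $f$-generated. Let $s$ be a section of $\sN$, where $\sN$ is $\cO_X$ or $\sH$, and let $W$ be the union of the strata contained in $V(s)$. Assume that every log canonical center contained in $V(s)$ is contained in $W$. Then, for every effective Cartier divisor $D$ supported in $\Supp(B)$ and every $i$, the map
\[
R^if_*(\cI_W\sL)\xrightarrow{\ s\ }R^if_*\bigl(\cI_W\sL\otimes\sN(D)\bigr)
\]
is injective.
\end{theorem}

\begin{proof}
\step{1}{Reduction to Situation \ref{sit}.}
We may assume that $Y$ is affinoid with ring $A$, and that $D$ is a multiple of $rB$. In case (IV), base change from $\Spa(A,A^+)$ to $\Spa(A,A^\circ)$ gives a proper morphism of rigid spaces with the same \v Cech complexes. In case (III), extend $k$ so that it is non-trivially valued and $X$ and $Y$ are strictly analytic. This extension is faithfully flat and regular on the rings of affinoids \cite{Duc09}, and it commutes with cohomology and dualizing complexes. The various notions of properness agree by \cite{Tem00}. So we are in Situation \ref{sit}, and it suffices to prove injectivity at $y$.

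\step{2}{We may assume that $\fm=(t_0,\dots,t_d)$, where no $t_l$ vanishes identically on a log canonical center.}
Multiply $X$ and $Y$ by a line or a disc with coordinate $u$, and replace $y$ by $(y,0)$. This does not change the fiber. By flat base change, it is enough to prove the new statement. If $x_1,\dots,x_d$ generate the old maximal ideal, take the generators $u,u+x_1,\dots,u+x_d$.

\step{3}{Passing to a resolution.}
Apply Proposition \ref{prop:resolution} to $s,t_0,\dots,t_d$, and put $\sL'=\mu^*\sL(R)$. The map $\cI_W\sL\to\RR\mu_*\sL'$ is split injective. So it suffices to prove that
\[
R^i(f\mu)_*\sL'\longrightarrow R^i(f\mu)_*\bigl(\sL'(D')\bigr),\qquad D'=\dv(\mu^*s')+\mu^*D,
\]
is injective at $y$. For $q\gg0$, choose a general member $H$ of $\mu^*(\sH^q\otimes\sN^{-1})$, transversal to $(X',B_0+\sum E_i)$, by Lemma \ref{lem:bertini}. Then
\[
\sL'^{\,rq}\simeq\omega^{[rq]}_{(X',B'')},\qquad B''=B'+\frac{1}{rq}\bigl(\dv(\mu^*s')+H\bigr),
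\]
and every $E_i$ has coefficient in $(0,1)$ in $B''$.

After renaming, we have $\sL^r\simeq\omega^{[r]}_{(X,B)}$ and
\[
B=B_0+\sum b_iE_i\quad(0<b_i<1),\qquad\fm\cO_X=\cO_X(-F),\quad F=\sum n_iE_i,
\]
where $\{E_i\}$ is transversal to $(X,B_0)$. We must show that $\sL\to\sL(D)$ is injective on the stalks at $y$ of the higher direct images, for $D\ge0$ monomial and supported in $\Supp(B)$.

\step{4}{The leading term of a class.}
Fix a degree $\ell$ and a nonzero class $\alpha\in(R^\ell f_*\sL)_y$. For $c\ge0$ put
\[
\sL_c=\sL\Bigl(-\sum\lfloor b_i+cn_i\rfloor E_i\Bigr).
\]
This filtration is decreasing, its jumps are rational and discrete, and $\sL_n=\fm^n\sL$ for integers $n\ge0$.

The morphism $f$ factors through the blowup of $Y$ along $\fm$. Coherence of the higher direct images on that blowup, together with Serre's finiteness theorem, shows that $\bigoplus_nH^\ell(X,\sL_n)$ is finite over $\bigoplus_n\fm^n$. By Krull's intersection theorem, $\alpha$ does not lift to $\sL_n$ for $n\gg0$.

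Hence there is a jump $c>0$ such that $\alpha$ lifts to $\sL_{c-\varepsilon}$ for small $\varepsilon>0$, but not to $\sM=\sL_c$. We have $\sL_{c-\varepsilon}=\sM(G)$, where $G$ is the sum of the $E_i$ with $b_i+cn_i\in\ZZ$. Note that $G\le F$. Any lift $\alpha'\in(R^\ell f_*\sM(G))_y$ of $\alpha$ has nonzero image
\[
\bar\alpha\in H^\ell\bigl(X,\sM(G)/\sM\bigr).
\]

\step{5}{Conclusion.}
The sheaf $\cO_X(-F)$ is globally generated. Choose an integer $m>c$ and a general member $H'$ of $\cO_X(-mF)$, transversal to $(X,B)$. Put
\[
\Delta=B_0+\sum\{b_i+cn_i\}E_i+\frac cmH',
\]
where braces denote fractional parts. Then $\sM^{r'}\simeq\omega^{[r']}_{(X,\Delta)}$ for sufficiently divisible $r'$. Every $E_i$ occurs in exactly one of $\Delta$ and $G$. So there are an effective integral monomial divisor $D_1$ supported in $\Supp(\Delta)$ and an integer $N\ge1$ with
\[
\sM(G)\subseteq\sL\subseteq\sL(D)\subseteq\sM(D_1+NG).
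\]
If $\alpha$ mapped to zero in $(R^\ell f_*\sL(D))_y$, then $\bar\alpha$ would map to zero in $H^\ell(X,\sM(D_1+NG)/\sM(D_1))$. This contradicts Proposition \ref{prop:key}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:gnc}, it suffices to treat Stanley--Reisner pairs. Part (i) is Theorem \ref{thm:inj} with $\sH=\cO_X$ and $s=1$. Part (ii) is the case $\sN=\sH$, $W=\emptyset$, $D=0$.

\smallskip
For (iii), let $Y$ be affinoid with ring $A$. Refine $X$ by $\lfloor B\rfloor$ and replace $B$ by its fractional part, so that the log canonical centers are the strata. For a stratum $S$, let $\fp_S\subseteq A$ be the ideal of functions vanishing on $S$. It is prime, since the normalization of $S$ is connected and regular.

Let $\fp$ be an associated prime of $H^i(X,\sL)$, and let $W$ be the union of the strata with $\fp\subseteq\fp_S$. By prime avoidance, some $h\in\fp$ vanishes identically on no other stratum. Theorem \ref{thm:inj} with $s=h$ shows that $h$ is a nonzerodivisor on $H^i(X,\cI_W\sL)$. Since $h$ kills $H^{i-1}(W,\sL|_W)$, the connecting map vanishes, and
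\[
0\longrightarrow H^i(X,\cI_W\sL)\longrightarrow H^i(X,\sL)\longrightarrow H^i(W,\sL|_W)
\]
is exact. A submodule $A/\fp$ of the middle term is killed by $h$, so it embeds in the last term. That term is killed by $\bigcap_{S\subseteq W}\fp_S$. Hence $\fp\supseteq\fp_S\supseteq\fp$ for some $S\subseteq W$, which proves (iii).

\smallskip
For (iv) we use Koll\'ar's argument \cite{Kol86}. As in Step 1 of the proof of Theorem \ref{thm:inj}, we may assume that $g\circ f$ is as in Situation \ref{sit}, and work at a point $z\in Z$. We induct on $\dim g^{-1}(z)$, the case of an empty fiber being trivial.

Choose $m>0$ such that $\sA^m$ is globally generated and $R^pg_*(R^qf_*\sL\otimes\sA^m)=0$ for all $p>0$ and all $q$. Let $Y_1$ be the zero locus of a general section of $\sA^m$, and let $X_1=f^{-1}(Y_1)$. By Lemma \ref{lem:bertini}, the inductive hypothesis applies to $X_1\to Y_1\to Z$ and $\sL_1=\sL(X_1)|_{X_1}$.

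Since $\sL^{rm}\simeq\omega^{[rm]}_{(X,B)}\otimes f^*\sA^m$, part (ii) applies to the divisor $X_1$, both for $f$ and for $g\circ f$. For $f$ it gives exact sequences
\[
0\longrightarrow R^qf_*\sL\longrightarrow R^qf_*\sL\otimes\sA^m\longrightarrow R^qf_*\sL_1\longrightarrow0,
\]
and so $R^pg_*R^qf_*\sL=0$ for $p\ge2$. The Leray spectral sequence now embeds $R^1g_*R^qf_*\sL$ in $R^{q+1}(g\circ f)_*\sL$. By the choice of $m$, this subsheaf maps to zero in $R^{q+1}(g\circ f)_*(\sL(X_1))$. It vanishes by part (ii) for $g\circ f$. \qed

\subsection{Counterexamples without condition (P)}\label{sec:examples}
Let $C$ be a connected smooth projective complex curve and $\lambda$ an ample invertible sheaf on $C$. Suppose that $h\colon P\to C$ is smooth and proper, with
\begin{equation}\label{eq:negative}
h_*\cO_P=\cO_C,\qquad\omega_P\simeq h^*(\omega_C\otimes\lambda^{-1}).
\end{equation}
We show that all four conclusions of Theorem \ref{thm:main} then fail.

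Put $\sL=\omega_P\otimes h^*\lambda=h^*\omega_C$. We have $H^1(C,h_*\sL)\ne0$, contrary to (iv). Let $D$ be the pullback of a reduced member of $|\lambda^r|$. The subspace $H^1(C,\omega_C)\subseteq H^1(P,\sL)$ maps to zero in $H^1(P,\sL(D))$. For the map from $P$ to a point, this violates (i) with $B=D/r$, and (ii) with $B=0$.

Finally, let $X$ be the total space of $h^*\lambda^{-1}$. It maps properly onto the cone $Y=\Spec\bigoplus_{n\ge0}H^0(C,\lambda^n)$, or onto its analytification. Factoring this map $f$ through the total space of $\lambda^{-1}$, we see that $R^1f_*\omega_X$ contains the sheaf associated to
\[
\bigoplus_{n\ge0}H^1(C,\omega_C\otimes\lambda^n)=\CC.
\]
So the vertex is an associated point, contrary to (iii).

\begin{example}[Complex manifolds]
Let $P\to\mathbf P^1$ be Blanchard's threefold, the twistor family of a two-dimensional complex torus. It is the quotient of the total space of $\cO(1)^{\oplus2}$ by a lattice of sections. So \eqref{eq:negative} holds with $\lambda=\cO(2)$. The fibers of $h$ are K\"ahler, so this example also shows that in (iv), condition (P) is needed for $g\circ f$ and not only for $f$.
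\end{example}

\begin{example}[Stacks]
Let $J\to C$ be an abelian scheme whose Hodge line bundle $\lambda$ is ample. One comes from any complete curve in a fine moduli space of polarized abelian threefolds. The classifying stack $P=BJ$ is smooth and proper over $C$. The atlas $C\to P$ is a $J$-torsor, with relative canonical sheaf $\lambda$. Since $J$ has no nontrivial characters, \eqref{eq:negative} follows.
\end{example}

\end{document}
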